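\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\tG}{\widetilde G}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\av}{av}
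\DeclareMathOperator{\Var}{Var}

\title{The phonon gap of a dilute lattice Bose gas\\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the spectral gap of a dilute three-dimensional lattice Bose gas in the thermodynamic limit. The particles interact through an on-site repulsion of arbitrary strength, with scattering length $\fa$, in a box of side $L$ surrounded by a condensate of density $\rho$. If first $L\to\infty$ and then $\rho\to0$, the gap is asymptotic to $\sqrt{16\pi\fa\rho}\,\sqrt3\,\pi/L$. This is the energy of the longest sound wave, as predicted by Bogoliubov and by Lee, Huang and Yang. The proof uses an exact hyperbolicity property of the ground state, and it needs the ground state energy only to leading order.
\end{abstract}

\section{Introduction and main result}

We study bosons on the cube $\Lambda=\{1,\dots,L\}^3\subset\bZ^3$, of volume $V=L^3$, which repel each other with strength $U>0$ when they occupy the same site. The complement of $\Lambda$ is filled with a condensate of density $\rho$. On the Fock space over $\Lambda$, the Hamilton operator is
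\begin{equation}\label{eq:H}
H=\sum_{\{x,y\}}(a_x-a_y)^*(a_x-a_y)+\frac U2\sum_{x\in\Lambda}n_x(n_x-1)-\mu N .
\end{equation}
The first sum runs over the nearest-neighbour edges with at least one endpoint in $\Lambda$, and $a_y=\sqrt\rho$ for $y\notin\Lambda$. Moreover $n_x=a_x^*a_x$ and $N=\sum_{x\in\Lambda}n_x$. If $\cG$ is the Green function of the Laplacian on $\bZ^3$, the scattering length $\fa$ is given by
\[
8\pi\fa=U\fb,\qquad \fb=\big(1+U\cG(0)/2\big)^{-1}.
\]
We choose $\mu=8\pi\fa\rho$, so that the density in $\Lambda$ equals $\rho$ to leading order (Lemma \ref{lm:energy}). The operator $H$ has compact resolvent and a simple lowest eigenvalue $E_0$. We are interested in the distance $\gamma_L$ between $E_0$ and the next eigenvalue.

The theory of Bogoliubov \cite{B} and of Lee, Huang and Yang \cite{LHY} makes two predictions for a dilute gas. The first is an expansion of the ground state energy. The second is that excitations of momentum $k$ have the energy
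\begin{equation}\label{eq:bog}
\sqrt{|k|^4+c_s^2|k|^2},\qquad c_s=\sqrt{16\pi\fa\rho}.
\end{equation}
The linear behaviour of \eqref{eq:bog} at small $k$ is the basis of the explanation of superfluidity. It implies that the gap in a large box is of order $1/L$, while it is of order $1/L^2$ in the ideal gas.

The first prediction is now a theorem in the thermodynamic limit. For the continuum gas, the second order upper bound is due to Yau and Yin \cite{YY}, with a simpler proof and a better rate in \cite{BCS}, and the lower bound to Fournais and Solovej \cite{FS}. The upper bound has been extended to third order \cite{BOSS} and to hard spheres \cite{BBCOS}. On the lattice, the leading term was established in \cite{MNW}. Condensation and the depletion formula in the thermodynamic limit are the subject of the recent preprints \cite{O1,O2}.

The second prediction has been verified in limits where the size of the box is tied to the other parameters. The spectrum is known in the mean-field regime \cite{Se,DN}, in the Gross-Pitaevskii regime $L\sim\rho^{-1/2}$ \cite{BBCS}, and somewhat beyond it \cite{BrCS}, up to $L\ll\rho^{-7/13}$ \cite{Br}. These works compute the total energy with an error smaller than the gap, which is impossible if $L\to\infty$ at fixed density. In that limit, the free energy \cite{HHNST} detects \eqref{eq:bog} on the scale $|k|\sim c_s$. For $k\to0$ there are conjectures \cite{CDZ}, renormalization group studies \cite{Ben,BFKT} and upper bounds from sum rules \cite{W,St}. We know of no published lower bound of order $1/L$ for the gap of an interacting Bose gas, in more than one dimension, with fixed potential and fixed density.

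In this paper we prove such a bound for \eqref{eq:H}, with the constant given by \eqref{eq:bog}, without any smallness assumption on $U$. Let $\lambda_L=3\pi^2L^{-2}(1+O(1/L))$ be the lowest eigenvalue of the Dirichlet Laplacian $-\Delta$ on $\Lambda$. Let $\varphi$ be its normalized eigenfunction and set $\hat n=\sum_x\varphi(x)n_x$.

\begin{theorem}\label{thm:main}
Let $0<U<\infty$. Then
\begin{equation}\label{eq:main}
\lim_{\rho\to0}\ \limsup_{L\to\infty}\ \bigg|\frac{\gamma_L}{\sqrt{16\pi\fa\rho\,\lambda_L}}-1\bigg|=0 .
\end{equation}
In the same limit, the variance of $\hat n$ in the ground state $\psi$ is asymptotic to $\rho\sqrt{\lambda_L}/c_s$, and the excitation energy of the state $(\hat n-\langle\psi,\hat n\psi\rangle)\psi$ is asymptotic to $\gamma_L$.
\end{theorem}

{\it Remark:} in particular, for every fixed small $\rho$, the product $L\gamma_L$ stays between two positive constants as $L\to\infty$. The last two statements say that the structure factor of the lowest mode is $|k|/c_s$, and that Feynman's one-phonon state \cite{F} is asymptotically optimal.

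\medskip

{\it Remark:} the argument of Section \ref{sec:setting} requires an on-site interaction, and the boundary condition is used to fix the phase. We do not treat continuum potentials, hard cores, periodic boxes with a fixed number of particles, or the higher eigenvalues.

\medskip

Throughout the paper $o(1)$ denotes a quantity that vanishes in the iterated limit of \eqref{eq:main}, and $o_L(1)$ one that vanishes already as $L\to\infty$. We always take $\rho$ small and $L$ large depending on $\rho$. Constants $c,C>0$ may depend on $U$.

To explain the proof, we identify the Fock space with $L^2(\mathsf p)$. Here $\mathsf p$ is the law of independent Poisson variables $X=(n_x)_{x\in\Lambda}$ with mean $\rho$, and $(a_x\Psi)(X)=\sqrt\rho\,\Psi(X+x)$. The configuration $X+x$ has one more particle at $x$, and $X+x=X$ if $x\notin\Lambda$. The normalized ground state $\psi$ is a positive function. We write $\E$ for the expectation with respect to $\psi^2\mathsf p$, and $\|G\|^2=\E\,G^2$. We define
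\[
\phi_X(x)=\frac{\psi(X+x)}{\psi(X)},\qquad b_X(x,y)=\frac{\phi_{X+x}(y)}{\phi_X(y)}=\frac{\psi(X+x+y)\,\psi(X)}{\psi(X+x)\,\psi(X+y)},
\]
and we often omit the index $X$. The excitation energy of a real state $G\psi$ is
\begin{equation}\label{eq:E}
\begin{split}
\cE(G)&=\langle G\psi,(H-E_0)G\psi\rangle=\rho\,\E\,D_X\big(G(X+\cdot)\big),\\
D_X(\xi)&=\sum_{\{x,y\}}\phi_X(x)\phi_X(y)\big(\xi(x)-\xi(y)\big)^2 .
\end{split}
\end{equation}
We call $G$ \emph{admissible} if $|G\psi|$ is bounded by a polynomial in $N$. The first ingredient is an exact inequality, which holds for all values of the parameters.

\begin{prop}\label{prop:bochner}
Let $F\psi$ be a real eigenvector of $H$ with eigenvalue $E_0+\gamma$, $\gamma>0$, and let $f_X(x)=F(X+x)-F(X)$. Then there are vectors $g_X\in\bR^\Lambda$ such that $\Gamma(X)=\sum_xg_X(x)f_X(x)$ is non-negative, admissible, not identically zero, and
\begin{multline}\label{eq:bochner}
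\cE(\Gamma)+U\,\E\Big[\Gamma\sum_{x\in\Lambda}b(x,x)g(x)^2\Big]\\
+\rho\,\E\sum_{\{x,y\}}\big(\Gamma(X+x)+\Gamma(X+y)\big)\phi(x)\phi(y)\big(f(x)-f(y)\big)^2\le2\gamma\,\E\,\Gamma^2 .
\end{multline}
\end{prop}

The second and third terms play the role of the compressibility and of the phase stiffness. To evaluate them we show that $\phi\simeq1$ and $Ub(x,x)\gtrsim8\pi\fa$. Since $\Gamma$ may be concentrated on configurations that are very unlikely in the ground state, we have to do this in every state of low energy. We denote by $\av_x$ the average over $x\in\Lambda$.

\begin{prop}\label{prop:flat}
Let $G\ge0$ be admissible, with $\|G\|=1$ and $\cE(G)\le1/L$. Then there is a set $\cA$ of configurations with $\E\,G^2\one_\cA=1-o(1)$, such that for all $X\in\cA$, all $x\in\Lambda$ and all $f:\bZ^3\to\bR$ vanishing outside $\Lambda$,
\begin{equation}\label{eq:flat}
G(X+x)\ge(1-o(1))\,G(X),\qquad \fb\lambda_L\sum_{y\in\Lambda}\frac{f(y)^2}{b_X(y,y)}\le(1+o(1))\,D_X(f).
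\end{equation}
The errors are uniform in $G$. Moreover $\av_x\E(\phi(x)-1)^2=o(1)$.
\end{prop}

The upper bound on the gap comes from a sum rule, applied to a creation operator that is dressed with the two-body correlations.

\begin{prop}\label{prop:trial}
We have $\cE(\hat n)=(1+o(1))\rho\lambda_L$ and $\Var\hat n\ge(1-o(1))\rho\gamma_L/c_s^2$.
\end{prop}

These three statements imply the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\gamma_L\Var\hat n\le\cE(\hat n)$, Prop.~\ref{prop:trial} gives $\gamma_L\le(1+o(1))c_s\sqrt{\lambda_L}$. In particular $2\gamma_L\le1/L$ if $\rho$ is small.

We apply Prop.~\ref{prop:bochner} with $\gamma=\gamma_L$. By \eqref{eq:bochner}, the function $G=\Gamma/\|\Gamma\|$ satisfies the assumptions of Prop.~\ref{prop:flat}. Let $A=U\sum_xb(x,x)g(x)^2$. For $X\in\cA$, the Cauchy-Schwarz inequality and \eqref{eq:flat} give
\[
\Gamma^2\le\frac AU\sum_x\frac{f(x)^2}{b(x,x)}\le(1+o(1))\frac{A\,D_X(f)}{8\pi\fa\lambda_L}.
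\]
Hence $A+2\rho D_X(f)\ge(2-o(1))c_s\sqrt{\lambda_L}\,\Gamma$. We insert this and the first bound in \eqref{eq:flat} into \eqref{eq:bochner}, dropping all contributions from outside $\cA$. We find
\[
2\gamma_L\,\E\,\Gamma^2\ge(2-o(1))\,c_s\sqrt{\lambda_L}\;\E\,\Gamma^2\one_\cA ,
\]
which proves \eqref{eq:main}. The upper and lower bounds for $\Var\hat n$ now agree, and the remaining claims follow.
\end{proof}

We prove Prop.~\ref{prop:bochner} in Section \ref{sec:setting}. The starting point is that the matrix $\psi(X+x+y)$ has only one positive eigenvalue. In other words, $\psi$ is Lorentzian in the sense of Br\"and\'en and Huh \cite{BH}. The preservation of such properties by on-site interactions goes back to the Lee-Yang theory \cite{LS,BB}, which has recently been used to derive gaps linear in an external field for spin systems \cite{RT,BGLW}. One step of our proof is the trickle-down argument of \cite{Op,ALOV,BH}; see also \cite{SvH}. The inequality \eqref{eq:bochner} is of Bakry-\'Emery type \cite{BE}. Related arguments were applied to Glauber dynamics in \cite{BCDP,KKO}, but here the metric is built from the ground state itself.

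Prop.~\ref{prop:flat} is proved in Sections \ref{sec:local}--\ref{sec:dilute}. As in the proof of condensation in \cite{O1}, the transience of three-dimensional space is essential. We use it through electrical flows instead of random paths. Section \ref{sec:trial} contains the proof of Prop.~\ref{prop:trial}, and Appendix \ref{app} two standard estimates. The only result on interacting bosons that we import is the leading order of the energy \cite{MNW}.

\section{Setting and hyperbolicity}\label{sec:setting}

We merge all sites outside $\Lambda$ into one point $\partial$ and set $\bar\Lambda=\Lambda\cup\{\partial\}$. We have $H=H_0+\cV$, where $\cV=\frac U2\sum_xn_x(n_x-1)-\mu N$ and
\[
H_0\Psi(X)=\sum_{X\to X'}c(X,X')\big(\Psi(X)-\Psi(X')\big).
\]
The sum runs over the moves $X'=X-x+y$ along oriented edges $(x,y)$, with $X-\partial=X$. The rate $c(X,X')$ is $n_x$ if $x\in\Lambda$ and $\rho$ if $x=\partial$. Thus $-H_0$ generates independent random walks, which are created and absorbed at the boundary. We define $\cL G=\psi^{-1}(H-E_0)(G\psi)$, so that $\cE(G)=\E\,G\cL G$. The Poisson weights satisfy $(n_x+1)\mathsf p(X+x)=\rho\,\mathsf p(X)$, and therefore
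\begin{equation}\label{eq:mecke}
\E\big[n_x\,G\big]=\rho\,\E\big[\phi(x)^2\,G(X+x)\big].
\end{equation}
For $q\in\bR^{\bar\Lambda}$, let $(\fh_Xq)(\partial)=0$ and $(\fh_Xq)(x)=\sum_{y\sim x}(q(x)-q(y))+(Un_x-\mu)q(x)$ for $x\in\Lambda$. Separating the added particle from the others, we find
\begin{equation}\label{eq:inter}
(H\Psi)(X+x)=\big(H\,\Psi(\cdot+x)\big)(X)+\big(\fh_X\Psi(X+\cdot)\big)(x).
\end{equation}
For $\Psi=\psi$ this gives, with $\phi=1$ outside $\Lambda$,
\begin{equation}\label{eq:ghost}
\cL\phi(x)=\Delta\phi(x)-(Un_x-\mu)\phi(x).
\end{equation}
Applying \eqref{eq:inter} twice, we see that the matrix $B_X(x,y)=\psi(X+x+y)$, indexed by $\bar\Lambda$, satisfies
\begin{equation}\label{eq:B}
(HB)_X+\fh_XB_X+B_X\fh_X^T+U\operatorname{diag}_\Lambda B_X=E_0B_X .
\end{equation}
Here $H$ acts on the variable $X$, and $\operatorname{diag}_\Lambda$ keeps the diagonal entries in $\Lambda$.

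The next lemma ensures that all our sums converge absolutely. In this section polynomial bounds may depend on all parameters.

\begin{lemma}\label{lm:apriori}
The function $\psi$ is bounded, every eigenvector $\Psi$ satisfies $|\Psi|\le C_\Psi\psi^{3/4}$, and $\phi_X(x)^{\pm1}$ is bounded by a polynomial in $N$.
\end{lemma}
\begin{proof}
Let $H\Psi=E\Psi$ and $0\le s<1$. By concavity, $H\psi^s\ge(sE_0+(1-s)\cV)\psi^s$. Outside a finite set we therefore have $H\psi^s\ge E\psi^s$ and $\cV\ge E+1$. For large $C$, the function $u=(|\Psi|-C\psi^s)_+$ vanishes on this set and satisfies $Hu\le Eu$. Testing with $(1-N/n)_+^2u$ and letting $n\to\infty$, we get $u=0$. We take $s=0$ and $s=3/4$. Finally, the eigenvalue equation bounds $\psi(X')/\psi(X)$ by a polynomial for every move, and $X$ and $X+x$ are at most $L$ moves apart.
\end{proof}

A symmetric matrix $B$ with positive entries is called \emph{hyperbolic} if it has exactly one positive eigenvalue. In this case
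\begin{equation}\label{eq:reverse}
(g\cdot Bg)(w\cdot Bw)\le(g\cdot Bw)^2\qquad\text{for all real $g$ and all }w\ge0 .
\end{equation}
Taking the Schur complement of the entry $(\partial,\partial)$, we see that $B_X$ is hyperbolic if and only if the matrix $K_X(x,y)=1-b_X(x,y)$, indexed by $\Lambda$, is positive semidefinite. We will also use that, for a move $X'=X-x+y$,
\begin{equation}\label{eq:exchange}
B_{X'}(x,\cdot)=B_X(y,\cdot).
\end{equation}

\begin{lemma}\label{lm:hyp}
For every $X$, the matrix $B_X$ is hyperbolic and invertible, and $\psi(X)\|B_X^{-1}\|$ is bounded by a polynomial in $N$. In particular $K_X>0$.
\end{lemma}
\begin{proof}
We call a bounded function $\Psi>0$ Lorentzian if all the matrices $B_X[\Psi]=(\Psi(X+x+y))_{x,y\in\bar\Lambda}$ are hyperbolic. Constants are Lorentzian, and so are positive bounded pointwise limits of Lorentzian functions. By Trotter's formula, it is enough to show that $e^{-t\cV}$ and $e^{-tH_0}$ preserve this property. Multiplication by $e^{-t\cV}$ replaces $K$ with $K+(1-e^{-tU})\operatorname{diag}_\Lambda b$, which is again positive semidefinite.

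Next, let $w>0$ be a probability vector on $\bar\Lambda$. We claim that $\sum_zw(z)\Psi(\cdot+z)$ is Lorentzian. Its matrix is $M=\sum_zw(z)B_{X+z}[\Psi]$. By \eqref{eq:reverse} and the symmetry of $\Psi(X+x+y+z)$,
\[
g\cdot B_{X+z}[\Psi]g\le(Mg)(z)^2/(Mw)(z).
\]
Thus $M\le MT^{-1}M$, where $T$ is diagonal with entries $(Mw)(z)/w(z)$. Every eigenvalue $\beta$ of $T^{-1}M$ therefore satisfies $\beta\le\beta^2$. This matrix has positive entries and fixes $w$. By the Perron-Frobenius theorem its other eigenvalues are below one, and hence non-positive. This proves the claim, which extends to $w\ge0$ by continuity.

Let $\xi$ be the configuration of the free process at time $t$, started from $X$. It is a limit of sums of independent random particles in $\bar\Lambda$. By the claim, the mean $\bar B$ of $B_\xi[\Psi]$ is hyperbolic. So is $B_X[e^{-tH_0}\Psi]=p_t\bar Bp_t^T$, where $p_t$ is the kernel of the random walk absorbed at $\partial$.

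To bound the inverse, let $g$ be a unit eigenvector of $B_X/\psi(X)$ with eigenvalue $\beta$. By \eqref{eq:reverse} and \eqref{eq:exchange}, $g\cdot B_{X'}g\le(B_Xg)(y)^2/B_{X'}(x,x)$ for every move. Testing \eqref{eq:B} with $g$, we obtain $\sum_{x\in\Lambda}g(x)^2\le\mathrm{poly}(N)(|\beta|+\beta^2)$. Since $g(\partial)=\beta g(\partial)-\sum_{x\in\Lambda}\phi(x)g(x)$, the same bound holds for $g\cdot g=1$. Hence $|\beta|\ge1/\mathrm{poly}(N)$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:bochner}]
Let $q_X(x)=(F\psi)(X+x)$ for $x\in\bar\Lambda$, and define
\[
v_X=B_X^{-1}q_X,\qquad R(X)=v_X\cdot q_X .
\]
By \eqref{eq:inter}, $(Hq)_X+\fh_Xq_X=(E_0+\gamma)q_X$. We multiply this equation by $2v_X$ and subtract \eqref{eq:B} tested with $v_X$. The terms with $\fh_X$ cancel. Marking quantities at $X'$ with a prime, we get
\[
\cV R+\sum_{X\to X'}c(X,X')\big(R-2v\cdot q'+v\cdot B'v\big)-U\sum_{x\in\Lambda}B(x,x)v(x)^2=(E_0+2\gamma)R .
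\]
We have $2v\cdot q'-v\cdot B'v=R'-(v-v')\cdot B'(v-v')$. If $X'=X-x+y$, then \eqref{eq:exchange} gives
\[
(B'v)(x)=(Bv)(y)=q(y)=q'(x)=(B'v')(x).
\]
So \eqref{eq:reverse}, with $w=\delta_x$, implies $(v-v')\cdot B'(v-v')\le0$. We conclude that
\begin{equation}\label{eq:R}
(H-E_0-2\gamma)R\ge U\sum_{x\in\Lambda}B(x,x)v(x)^2 .
\end{equation}
We now set $g=K^{-1}f$ and $\Gamma=f\cdot K^{-1}f$. Solving $Bv=q$, we find $\phi v=-g$ on $\Lambda$ and $R=\psi(F^2-\Gamma)$. By Lemmas \ref{lm:apriori} and \ref{lm:hyp}, $\Gamma\ge0$ is admissible. It does not vanish identically, because $F$ is not constant. From $\cL F=\gamma F$ we can compute $\cL F^2$, and \eqref{eq:R} becomes
\[
\cL\Gamma+U\sum_{x\in\Lambda}b(x,x)g(x)^2+\sum_{X\to X'}c(X,X')\frac{\psi(X')}{\psi(X)}\big(F(X')-F(X)\big)^2\le2\gamma\Gamma .
\]
Multiplying by $\Gamma$ and using \eqref{eq:mecke}, we obtain \eqref{eq:bochner}.
\end{proof}

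\section{Local estimates}\label{sec:local}

Let $Q_r(x)$ be the cube with center $x$ and radius $r$. Our first lemma bounds the local density in terms of the \emph{total} excitation energy, uniformly in the volume.

\begin{lemma}\label{lm:density}
For every real $G$ the following bounds hold.
\begin{enumerate}
\item[i)] For $y\in\Lambda$ we have $\E\,G^2n_y^2\le C(\rho\|G\|^2+\cE(G))$. In particular, for every $\delta>0$, $\E\,G^2n_y\le\delta\cE(G)+C_\delta\|G\|^2$.
\item[ii)] If $r\ge1$, $0\le\kappa\le Cr^{-3}$ and $\sum_y\kappa(y)\le1$, then
\[
\E\,G^2\sum_y\kappa(y)n_y\le C\rho\|G\|^2+C(r^{-1}+\rho^{1/6})\cE(G).
\]
\item[iii)] If $1\le r\le\rho^{-1/2}$ and $Q_{3r}(x)\subset\Lambda$, then the kinetic energy of $G\psi$ on the edges of $Q_{2r}(x)$ is at most $Cr(\rho\|G\|^2+\cE(G))$.
\end{enumerate}
\end{lemma}
\begin{proof}
We normalize $G$, set $\cF=\cE(G)$ and write $\langle\cdot\rangle$ for expectations in $G\psi$. Let $\sigma\ge0$ be such that $\chi=(-\Delta+\rho)^{-1}\sigma\le1/2$. Set $t=1-\chi$, with $t=1$ outside $\Lambda$. Let $H_t$ be obtained from the normal ordered form of $H$ by replacing $a_x$ with $t_xa_x$. Then $H_t\ge E_0$. Indeed, $H_t$ is the compression to the vacuum of auxiliary modes $c_x$ of a copy of $H$ acting on the modes $t_xa_x+(1-t_x^2)^{1/2}c_x$. Thus $\langle H-H_t\rangle\le\cF$.

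Writing $|A|^2=A^*A$, and $n_y=\rho$ outside $\Lambda$, we have
\[
|a_x-a_y|^2-|t_xa_x-t_ya_y|^2=(1-t_xt_y)|a_x-a_y|^2-(t_x-t_y)(t_xn_x-t_yn_y).
\]
We sum over the edges. The sum of $\chi$ over the boundary edges equals $\|\sigma\|_1-\rho\|\chi\|_1$, with unnormalized norms. This gives
\begin{equation}\label{eq:loss}
\frac12\sum_x\sigma_x\langle n_x\rangle+I\le\cF+\rho\|\sigma\|_1+C\rho\sum_x\chi_x\langle n_x\rangle ,
\end{equation}
where $I=\sum_{\{x,y\}}\max(\chi_x,\chi_y)\langle|a_x-a_y|^2\rangle+\frac U2\sum_x\chi_x\langle n_x(n_x-1)\rangle$.

To absorb the last term we use a cell decomposition, as in \cite{LY}. We divide $\Lambda$ into boxes $Q$ with sides between $l$ and $2l$, where $l=\lfloor(\eps/\rho)^{1/3}\rfloor$. By the cosine expansion, the effective resistance in a three-dimensional box is bounded. Hence $\av_Q\xi^2\le2\xi(y)^2+C\sum|\nabla\xi|^2$ for every $\xi:Q\to\bR$ and $y\in Q$. If $Q$ contains $N_Q\ge2$ particles, we apply this to each of them, with $y$ the position of the next one in cyclic order. It follows that the kinetic plus interaction energy inside $Q$ is at least $c(N_Q-1)/|Q|$.

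Let $\chi^-$ be the minimum of $\chi$ over each box. For a small fixed $\eps$, we obtain
\[
C\rho\sum_x\chi^-_x\langle n_x\rangle\le I/2+C'\rho^2\|\chi\|_1\le I/2+C'\rho\|\sigma\|_1 .
\]
By the method of images, the kernel of $(-\Delta+\rho)^{-1}$ at distance $d$ is bounded by $C/(1+d)$, and its gradient by $C(1+d)^{-2}e^{-c\sqrt\rho\,d}$. Therefore $\|\chi-\chi^-\|_1\le C(l^2+l\rho^{-1/2})\|\sigma\|_1\le C\rho^{-5/6}\|\sigma\|_1$. With $s=\max_y\langle n_y\rangle$, \eqref{eq:loss} now yields
\begin{equation}\label{eq:loss2}
\sum_x\sigma_x\langle n_x\rangle+I\le C\cF+C\|\sigma\|_1(\rho+\rho^{1/6}s).
\end{equation}
Since $\cG(0)<1/2$, we can take $\sigma=\delta_y$, and then $\chi_y\ge1/7$. This shows first $s\le C(\rho+\cF)$ and then i). For ii) we take $\sigma=cr\kappa$, using $\cG*\kappa\le C/r$. For iii) we take $\sigma=cr^{-2}\one_{Q_{2r}(x)}$, for which $\chi\ge c$ on $Q_{2r}(x)$.
\end{proof}

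Next, we need a capacity inequality with the conductances appearing in $D_X$. For $\ell\ge0$, let $\kappa_\ell$ be the probability distribution on $\bZ^3$ proportional to $(1+\ell+|z|)^{-4}$. We define
\[
\cR_{\ell,y}(X)=\sum_{z\in\bZ^3}\kappa_\ell(z-y)\,\phi_X(z)^{-2}.
\]
If $\xi$ is equal to a constant $\xi(\partial)$ outside $\Lambda$, then $\xi(z)-\xi(\partial)=\sum\nabla\cG(\cdot-z)\nabla\xi$. We average over $z$ and use $|\nabla\cG(z)|\le C(1+|z|)^{-2}$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:cap}
\av_{z\in Q_\ell(y)}|\xi(z)-\xi(\partial)|\le C\bigg(\frac{\cR_{\ell,y}(X)\,D_X(\xi)}{1+\ell}\bigg)^{1/2}.
\end{equation}

In the next lemma we apply \eqref{eq:cap} to a particle that is carried from $y$ to the boundary. An auxiliary particle is left behind at $y$. In this way the conductances are those of the original configuration.

\begin{lemma}\label{lm:removal}
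Let $\ell=\lceil\rho^{-1/3}\rceil$ and $r=K\rho^{-2/5}$, with $K$ fixed, and let $Q_{3r}(x)\subset\Lambda$. Set $\cR_y=\cR_{\ell,y}$ and $\cS_y=\av_{z\in Q_\ell(y)}\phi(z)^{-1}$. For every admissible $G\ge0$ there are functions $\eps_y\ge0$, $y\in Q_r(x)$, such that
\begin{gather}
\phi_X(y)\,G(X+y)\,\cS_y(X+y)\le G(X)+\cR_y(X+y)^{1/2}\eps_y(X),\label{eq:removal}\\
\av_{y\in Q_r(x)}\E\,\eps_y^2\le C_K\,\rho^{2/15}\big(\|G\|^2+\cE(G)/\rho\big).\label{eq:removal2}
\end{gather}
\end{lemma}
\begin{proof}
Let $Y=X+y$, $\Phi(z)=G(X+z)\phi_X(z)$ and $\xi_y=\Phi/\phi_Y$, so that $\xi_y(\partial)=G(X)$. Since $\av_{Q_\ell(y)}\phi^{-2}\le C\cR_y$, we have
\[
\Phi(y)\cS_y(Y)\le\av_{z\in Q_\ell(y)}\xi_y(z)+C\cR_y(Y)^{1/2}\Big(\av_{z\in Q_\ell(y)}(\Phi(z)-\Phi(y))^2\Big)^{1/2}.
\]
By \eqref{eq:cap} at the configuration $Y$, \eqref{eq:removal} holds with
\[
\eps_y^2=C\ell^{-1}D_Y(\xi_y)+C\av_{z\in Q_\ell(y)}(\Phi(z)-\Phi(y))^2 .
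\]
For neighbours $z,z'$, the quantity $\rho\,\E(\Phi(z)-\Phi(z'))^2$ is the kinetic energy of $G\psi$ on the edge $\{z,z'\}$. By Lemma \ref{lm:density} iii), the second term contributes at most $C(\ell/r)^2(\|G\|^2+\cE(G)/\rho)$ to \eqref{eq:removal2}.

For the first term we apply the identity
\[
s(G-G'/s)^2=(G-G')^2+G^2(s-1)+G'^2(s^{-1}-1)
\]
to each pair of neighbouring configurations, with $s$ the ratio of the two values of $\phi(y)$. With \eqref{eq:ghost}, we find
\[
\rho\,\E\,D_Y(\xi_y)=\cE(G)-\E\,G^2\frac{\cL\phi(y)}{\phi(y)}=\cE(G)+\E\,G^2\Big(Un_y-\mu-\frac{\Delta\phi(y)}{\phi(y)}\Big).
\]
Let $\theta$ be a cutoff, equal to one on $Q_r(x)$ and supported in $Q_{2r}(x)$. Then $-\sum_y\theta(y)^2\Delta\phi(y)/\phi(y)\le\sum|\nabla\theta|^2\le Cr$. With Lemma \ref{lm:density} i), we obtain
\[
\av_{y\in Q_r(x)}\rho\,\E\,D_Y(\xi_y)\le C\big(\cE(G)+r^{-2}\|G\|^2\big).
\]
Both $(\ell/r)^2$ and $(\rho\ell r^2)^{-1}$ are of order $\rho^{2/15}$, which proves \eqref{eq:removal2}.
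\end{proof}

\section{Inverse moments}\label{sec:moments}

In this section we show that $\phi$ is rarely small. We tilt the state toward the sites where $\phi$ is smallest. Equation \eqref{eq:ghost} forces the density near such a site to be at least of order $\rho$. On the other hand, by Lemma \ref{lm:removal}, it is at most of order $\rho\phi^2$. From now on $p=32$.

\begin{prop}\label{prop:moments}
Let $G$ be as in Prop.~\ref{prop:flat}. There is a function $0\le\tG\le G$ such that $G_x=\tG\,\phi(x)^{-p/2}$ satisfies
\begin{equation}\label{eq:moments}
\av_x\|G_x\|^2\le C,\qquad\av_x\cE(G_x)+\frac1V\sum_{\{x,y\}}\|G_x-G_y\|^2\le C\rho,\qquad\cE(\tG)\le CL^{-1/2}.
\end{equation}
Moreover, there is a set $\cA_0$ with $\E\,G^2\one_{\cA_0}=1-o_L(1)$, on which $\tG(X+x)=(1+o_L(1))G(X)$ uniformly in $x\in\bar\Lambda$.
\end{prop}

The cost of the tilt is controlled by the following inequality.

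\begin{lemma}\label{lm:tilt}
Let $\phi_i$ be finitely many positive functions, with $\phi_i^{\pm1}$ polynomially bounded, and let $w_i>0$. Let $G\ge0$ be admissible, and set $\pi_i=w_i\phi_i^{-p}/\sum_jw_j\phi_j^{-p}$. Then
\[
\frac2p\sum_i\cE(G\sqrt{\pi_i})\le2\cE(G)-\sum_i\E\Big[G^2\pi_i\frac{\cL\phi_i}{\phi_i}\Big].
\]
\end{lemma}
\begin{proof}
All terms are sums over pairs $\{X,X'\}$ of neighbouring configurations, with the same weights. Fix a pair, and let $s_i=\phi_i'/\phi_i$ and $Z=\sum_i\pi_is_i^{-p}$, so that $\pi_i'=\pi_is_i^{-p}/Z$. Let $\beta=\sum_i(\pi_i\pi_i')^{1/2}\le1$. By Jensen's inequality,
\[
\sum_i\pi_is_i\ge(Z^{1/2}\beta)^{-2/p},\qquad\sum_i\pi_i'/s_i\ge(Z^{-1/2}\beta)^{-2/p}.
\]
The contribution of the pair to $-\sum_i\E[G^2\pi_i\cL\phi_i/\phi_i]$ is therefore
\[
G^2\sum_i\pi_i(s_i-1)+G'^2\sum_i\pi_i'(s_i^{-1}-1)\ge2GG'\beta^{-2/p}-G^2-G'^2\ge\frac4pGG'(1-\beta)-(G-G')^2 .
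\]
Since $\sum_i(G\sqrt{\pi_i}-G'\sqrt{\pi_i'})^2=(G-G')^2+2GG'(1-\beta)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:moments}]
\emph{Step 1: smoothing.} Since $U$ is not small, we use geometric means of $\phi$ on many scales. Let $\sP=1+\tau\Delta$, with Dirichlet boundary conditions and $0<\tau\le1/12$. For $0\le k\le k_1=\lceil\rho^{-4/5}\rceil$, let
\[
u_k=\sP^k\log\phi,\qquad\omega_k=e^{-pu_k},
\]
with $\omega_k=1$ outside $\Lambda$. Given weights $w_k>0$, we set
\[
\cM=\sum_kw_k\sum_{x\in\Lambda}\omega_k(x),\qquad\tG=G\Big(1+\frac{\cM}{V\sqrt L}\Big)^{-1/2},\qquad G_{k,x}=\tG\,\omega_k(x)^{1/2}.
\]
Thus $G_x=G_{0,x}$. We introduce the averages
\begin{gather*}
m_k=\av_x\|G_{k,x}\|^2,\qquad m_k^\circ=\av_x\|G_{k,x}\|^2(\sP^k1)(x),\qquad t_k=\av_x\cE(G_{k,x}),\\
\nu_k=\av_x\E\,G_{k,x}^2(\sP^kn)(x),\qquad h_k=\av_x\E\,G_{k,x}^2\Delta u_k(x)+1/L .
\end{gather*}
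By the inequality of arithmetic and geometric means, by \eqref{eq:ghost}, and since $\Delta\phi/\phi\ge\Delta\log\phi$, we have
\[
e^{-u_k(x)}\cL e^{u_k(x)}\ge\sum_y\sP^k(x,y)\frac{\cL\phi(y)}{\phi(y)}\ge\Delta u_k(x)-U(\sP^kn)(x)+\mu(\sP^k1)(x).
\]
We apply Lemma \ref{lm:tilt} to the functions $e^{u_k(x)}$, with weights $w_k$, together with the constant function $1$, with weight $V\sqrt L$. Since $\sqrt L\,\cE(G)=o_L(1)$, we obtain
\begin{equation}\label{eq:basic}
\frac{\sqrt L}{16}\cE(\tG)+\sum_kw_k\Big(\frac{t_k}{16}+h_k\Big)\le\sum_kw_k(U\nu_k-\mu m_k^\circ)+o_L(1).
\end{equation}

We record three elementary bounds. The inequality $\alpha\log(\alpha/\beta)\ge2\alpha-2\sqrt{\alpha\beta}$, summed over the oriented edges, and the convexity of the exponential give
\begin{equation}\label{eq:h}
h_k\ge\frac1{16V}\sum_{\{x,y\}}\|G_{k,x}-G_{k,y}\|^2,\qquad m_k-m_{k+1}\le p\tau h_k .
\end{equation}
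Next, we extend $\sP^j(x,\cdot)$ to a probability on $\bar\Lambda$, and we use $\omega_{k+j}^{1/2}\le\sP^j\omega_k^{1/2}$. Since $\av_x\sP^j(x,\partial)=o_L(1)$, expanding the square yields
\begin{equation}\label{eq:jensen}
\av_x\sum_{y\in\bar\Lambda}\sP^j(x,y)\|G_{k,y}-G_{k+j,x}\|^2\le m_k-m_{k+j}+o_L(1).
\end{equation}
Let $m=\max(m_0,1)$. Then $m_k\le2m$ for all $k$, and terms $o_L(1)$ can be bounded by $\rho m$.

\medskip
\emph{Step 2: choice of the weights.} Since $\sP(x,x)\ge1/2$, \eqref{eq:h} and \eqref{eq:jensen} give $\av_x\|G_{k,x}-G_{k+1,x}\|^2\le2p\tau h_k+o_L(1)$. We apply the first bound of Lemma \ref{lm:density} i) to $G_{k+1,x}$ and the second one to $G_{k,x}-G_{k+1,x}$. We fix first $\delta$ and then $\tau$ small enough, and find
\begin{equation}\label{eq:small}
U\nu_k\le t_k/64+h_k/2+C_1(\rho m+t_{k+1}).
\end{equation}
On the other hand, $\sP^k(x,y)\le C(\tau k)^{-3/2}$. If $k_0$ is a large constant, Lemma \ref{lm:density} ii) gives
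\begin{equation}\label{eq:large}
U\nu_k\le t_k/64+C_1\rho m\qquad\text{for }k\ge k_0 .
\end{equation}
The constant $C_1\ge1$ is independent of $k_0$ and of the weights. With $W\ge1$ to be fixed, we choose
\[
w_k=(64C_1)^{k-k_0}\quad\text{for }k\le k_0,\qquad w_k=W/(k_1-k_0)\quad\text{for }k>k_0 .
\]
A bar will denote the average over $k_0<k\le k_1$. We insert \eqref{eq:small} for $k<k_0$ and \eqref{eq:large} for $k=k_0$ into \eqref{eq:basic}. The result is
\begin{equation}\label{eq:basic2}
\frac{\sqrt L}{16}\cE(\tG)+\frac1{32}\sum_{k\le k_0}w_k(t_k+h_k)+\frac W{16}(\bar t+\bar h)\le C_2\rho m+W(U\bar\nu-\mu\bar m^\circ),
\end{equation}
with $C_2$ independent of $k_0$ and $W$. We fix $W$ so that $C_2\rho/W\le\mu/4$. Using \eqref{eq:large} for $\bar\nu$, we conclude that
\begin{equation}\label{eq:budget}
\bar t+\bar h\le C_3\rho m,\qquad\sqrt L\,\cE(\tG)+\sum_{k\le k_0}(t_k+h_k)\le C\rho m ,
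\end{equation}
where $C_3$ is independent of $k_0$. So \eqref{eq:moments} will follow once we show that $m\le C$. We may assume that $m=m_0$.

\medskip
\emph{Step 3: the density in the tilted state.} By \eqref{eq:h} and \eqref{eq:budget}, $m_0-m_k\le Ck_1\rho m=o(1)m$ for all $k$. The term $y=\partial$ in \eqref{eq:jensen} then shows that $m_k^\circ=(1+o(1))m$. Hence \eqref{eq:basic2} implies $U\bar\nu\ge\mu m/2$.

Since $1-\sP^k\le k(1-\sP)$, we have $\av_x\sum_y\sP^k(x,y)\|G_y-G_x\|^2\le Ckh_0=o(1)m$. With \eqref{eq:jensen}, we get $\av_x\|G_{k,x}-G_x\|^2=o(1)m$. We apply Lemma \ref{lm:density} ii) to this difference and average over $k$. We obtain
\[
\bar\nu\le2\av_x\E\,G_x^2\,\overline{(\sP^kn)}(x)+C(\tau k_0)^{-1/2}C_3\rho m+o(1)\rho m .
\]
We fix $k_0$ so large that the second term is at most $\mu m/(4U)$. The first term is then at least $c\rho m$.

For any $\eps>0$, the kernel $\overline{\sP^k}(x,\cdot)$ is bounded by $C_\eps r^{-3}\one_{Q_r(x)}$ plus a remainder of mass $\eps$, where $r=K\rho^{-2/5}$ and $K=K(\eps)$. By Lemma \ref{lm:density} i) and \eqref{eq:budget}, the remainder contributes at most $C\eps\rho m$, so it can be dropped for a small fixed $\eps$.

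We can also drop the points $x$ with $Q_{3r}(x)\not\subset\Lambda$. Indeed, by the one-dimensional Poincar\'e inequality, they contribute at most $Cr^2h_0+o_L(1)=o(1)m$ to $m_0$. By Lemma \ref{lm:density} ii), their contribution to the density is then $o(1)\rho m$. We write $\av_{x,y}$ for the average over $x\in\Lambda$ and $y\in Q_r(x)$, with these points omitted. We have shown that
\begin{equation}\label{eq:lower}
\av_{x,y}\E\,G_x^2n_y\ge c\rho m .
\end{equation}

\medskip
\emph{Step 4: removal of a particle.} Let $\ell=\lceil\rho^{-1/3}\rceil$ and
\[
\Sigma_{xy}=\sum_z\kappa_\ell(z-y)\Big(\big(\phi(x)/\phi(z)\big)^{p/2}-1\Big)^2 .
\]
We claim that
\begin{equation}\label{eq:Sigma}
\av_{x,y}\E\,G_x^2n_y\Sigma_{xy}=\av_{x,y}\sum_z\kappa_\ell(z-y)\,\E\,n_y(G_z-G_x)^2=o(1)\rho m .
\end{equation}
The kernel $\kappa_\ell$ changes by a bounded factor over distances $\ell$. For an upper bound we may therefore replace $n_y$ with its average over $Q_\ell(y)$, and $Q_r(x)$ with $Q_{2r}(x)$. By Lemma \ref{lm:density} ii) and \eqref{eq:budget}, it is then enough to show that the average of $\|G_z-G_x\|^2$ is $o(1)m$. By \eqref{eq:h}, $\av_x\|G_{x+v}-G_x\|^2\le Cm\min(\rho|v|^2,1)$. Since $|z-x|\le\rho^{-9/20}$ outside a set of weight $o(1)$, \eqref{eq:Sigma} follows.

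There is a constant $\eps_0>0$ such that $\Sigma_{xy}\le\eps_0$ implies $\cR_y\le2\phi(x)^{-2}$ and $\cS_y\ge\phi(x)^{-1}/4$. If in addition $\phi(x)\le\theta$, with $0<\theta<1$, then $\cS_y^2\min(\cR_y^{-1},\theta^2)\ge1/32$. The event $\phi(x)>\theta$ contributes at most $\theta^{-p}\max_y\E\,\tG^2n_y\le C\theta^{-p}\rho(1+o_L(1)m)$ to \eqref{eq:lower}. Hence
\[
\rho^{-1}\av_{x,y}\E\big[G_x^2n_y\,\cS_y^2\min(\cR_y^{-1},\theta^2)\big]\ge(c-o(1))m-C\theta^{-p}.
\]
We now apply Lemma \ref{lm:removal} to $G_x$. We multiply \eqref{eq:removal} by $\min(\cR_y(X+y)^{-1/2},\theta)$, square, and take the expectation. By \eqref{eq:mecke} and \eqref{eq:budget}, the left side of the last display is at most $(2\theta^2+o(1))m$. For a small fixed $\theta$, this proves $m\le C$.

\medskip
\emph{Step 5: the set $\cA_0$.} We have $\E\,\tG^2\cM\le CV$. So the event $\cM>L^{1/4}V$ has probability at most $CL^{-1/4}$ with respect to the weight $G^2$. Outside this event, $\tG\ge(1-L^{-1/4})G$ and $\max_z\phi(z)^{-2}\le CL^{13/64}$. There, \eqref{eq:cap} with $\ell=0$ gives
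\[
\max_x|\tG(X+x)-\tG(X)|^2\le CL^{13/64}D_X\big(\tG(X+\cdot)\big).
\]
By \eqref{eq:E} and \eqref{eq:moments}, the right side has expectation at most $C\rho^{-1}L^{-19/64}$. By Markov's inequality, it is smaller than $L^{-1/5}\tG(X)^2$ with probability $1-o_L(1)$.
\end{proof}

\section{The dilute limit}\label{sec:dilute}

We now identify the typical values of $\phi$ and $b$, and prove Prop.~\ref{prop:flat}. Let $\bP$ be the law of the pair $(X,x)$, where $X$ has the law $G^2\psi^2\mathsf p$ and $x$ is uniform in $\Lambda$. We write $\phi=\phi_X(x)$ and $b=b_X(x,x)$. Replacing $G^2$ with $\tG^2$ changes probabilities by $o_L(1)$. We first observe that
\begin{equation}\label{eq:bounded}
\E_\bP\big[\one_{\cA_0}(\phi^{-p}+\phi^2+b^{-2})\big]\le C .
\end{equation}
The first term is bounded by \eqref{eq:moments}. For the others we use $b^{-2}\le\phi^2(1+\phi_{X+x}(x)^{-p})$. By \eqref{eq:mecke} and the definition of $\cA_0$, it remains to bound $\rho^{-1}\av_x\E(\tG^2+G_x^2)n_x$. This follows from Lemma \ref{lm:density} i) and \eqref{eq:moments}. In particular, the laws of $\phi$ are tight in $(0,\infty)$. Lemma \ref{lm:density} i) also gives $\E\,G^2N^2\le CV^2$, and therefore
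\begin{equation}\label{eq:Nbad}
\E\,G^2N\one_{\cA_0^c}+\E(G^2-\tG^2)N=o_L(1)V .
\end{equation}

\subsection{The pair correlation}

We show that, for every $\eps>0$,
\begin{equation}\label{eq:b}
\bP(b<\fb-\eps)=o(1).
\end{equation}
First we consider large separations. We apply \eqref{eq:cap} to $\xi=G_x(X+\cdot)$, on the cube $Q_R(x)$. By \eqref{eq:moments} and \eqref{eq:bounded}, the variables $\cR_{R,x}$ and $D_X(\xi)/G_x(X)^2$ are tight, uniformly in $R$. On $\cA_0$ we have $G_x(X+y)/G_x(X)=(1+o_L(1))\,b_X(x,y)^{-p/2}$. It follows that
\begin{equation}\label{eq:far}
b_X(x,y)\to1\text{ in probability as $R\to\infty$, for $y$ uniform in $Q_R(x)$,}
\end{equation}
uniformly for small $\rho$, after the limit $L\to\infty$.

Let $(X_s)$ be the Markov process with generator $-\cL$, and let $\mathbf P$ be its stationary law, with expectation $\mathbf E$. Let $x_s,y_s$ be independent random walks with generator $\Delta$, started at $x$ and stopped when they leave $\Lambda$. We apply the Feynman-Kac formula to $\psi=e^{-T(H-E_0)}\psi$ at the configuration $X+x+x$, and drop the factor containing $\mu$. This gives
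\begin{multline}\label{eq:FK}
\phi^2b\ge\mathbf E\Big[\exp\Big(-U\!\int_0^T\!\big(n_{x_s}(X_s)+n_{y_s}(X_s)+\one(x_s=y_s)\big)ds\Big)\\
\times\phi_{X_T}(x_T)\,\phi_{X_T}(y_T)\,b_{X_T}(x_T,y_T)\ \Big|\ X_0=X\Big],
\end{multline}
where the integrand is set to zero for stopped walks. We study the factors under the measure $\tG(X_0)^2d\mathbf P$, with $x$ uniform and $T$ fixed. We use that
\[
\mathbf E\big(F(X_T)-F(X_0)\big)^2\le2T\cE(F)
\]
for every $F$. With $F=\tG$, we see that the weight $\tG(X_0)^2$ can be replaced by $\tG(X_0)\tG(X_T)$ or by $\tG(X_T)^2$, up to an error $o_L(1)$ in total variation.

With the weight $\tG(X_0)\tG(X_T)$, the variable $X_s$ has the density $(e^{-s\cL}\tG)(e^{-(T-s)\cL}\tG)$ with respect to $\psi^2\mathsf p$. By Lemma \ref{lm:density} i), the expectation of $n_z(X_s)$ is at most $C\rho$. So the integral of the occupation numbers in \eqref{eq:FK} tends to zero in probability. Next, \eqref{eq:moments} gives
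\[
\av_x\mathbf E\big(G_{x_T}(X_T)-G_x(X_0)\big)^2\le CT\rho .
\]
Since $\phi$ is tight, $\phi_{X_T}(x_T)/\phi\to1$ in probability, and the same holds for $y_T$. Finally, the law of $y_T-x_T$ is bounded by $CT^{-3/2}$ and is concentrated at distances of order $\sqrt T$, up to errors $o_L(1)$. By \eqref{eq:far}, the last factor in \eqref{eq:FK} is close to one, with probability close to one, if $T$ is large.

For two free walks, the total time spent at the same site is exponential with mean $\cG(0)/2$. Hence $\mathbf E\exp(-U\int_0^T\one(x_s=y_s)ds)\ge\fb$. We restrict \eqref{eq:FK} to the event where the other factors are close to their limits. By Markov's inequality, this event has conditional probability close to one for most $(X,x)$. This proves \eqref{eq:b}.

\subsection{The insertion ratio}

Let $\phi_\infty$ be any limit in law of $\phi$ under $\bP$, in our iterated limit. We show that $\phi_\infty=1$.

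By \eqref{eq:mecke}, \eqref{eq:Nbad} and the tightness of $\phi$, both $X$ and $X+x$ belong to $\cA_0$ with probability $1-o_L(1)$. In this case $G(X+x+x)\ge(1-o_L(1))G(X)$. Applying \eqref{eq:mecke} twice, and then Lemma \ref{lm:energy}, we find
\[
\av_x\E\big[G(X+x+x)^2\phi^4b^2\big]=\rho^{-2}\av_x\E\,G^2n_x(n_x-1)\le\fb^2+o(1).
\]
With \eqref{eq:b} and Fatou's lemma, this shows that $\phi_\infty^4$ has mean at most one.

It remains to prove that $\phi_\infty^2$ has mean at least one. Let $\Phi_y=\phi_X(y)\tG(X+y)$. By \eqref{eq:mecke}, \eqref{eq:Nbad} and Lemma \ref{lm:energy}, $\av_y\E\,\Phi_y^2=1-o(1)$. We have to exclude that a part of this mass comes from very large values of $\phi$. By Lemma \ref{lm:density} i), the points $y$ within distance $4\rho^{-2/5}$ of the boundary contribute $o_L(1)$. For the other points we use Lemma \ref{lm:removal}, applied to $\tG$. We fix a large $M$ and distinguish three cases.

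If $\cR_y(X+y)\le M$ and $\cS_y(X+y)\ge1/M$, then $\Phi_y\le M\tG(X)+M^{3/2}\eps_y$, where $\av_y\E\,\eps_y^2=o(1)$. This case contributes at most
\[
\av_y\E\min(\Phi_y,2M\tG)^2+o(1)=\E_\bP\min(\phi,2M)^2+o(1).
\]
By Jensen's inequality, Lemma \ref{lm:density} i) and \eqref{eq:moments}, the case $\cR_y(X+y)>M$ contributes at most
\[
M^{-p/2}\rho^{-1}\av_y\sum_z\kappa_\ell(z-y)\,\E\,G_z^2n_y\le CM^{-p/2}.
\]
Finally, if $\cS_y<1/M$, then $\phi(z)>M/2$ for at least half of the points $z\in Q_\ell(y)$. At these points, the function $F_z=(\tG-(M/4)^{p/2}G_z)_+$ is at least $\tG/2$. It vanishes unless $\phi(z)>M/4$. Thus $\av_z\|F_z\|^2\le CM^{-2}+o_L(1)$ and $\av_z\cE(F_z)\le CM^p\rho$. By Lemma \ref{lm:density} ii), the last case contributes at most
\[
C\rho^{-1}\av_z\E\Big[F_z^2\av_{y\in Q_\ell(z)}n_y\Big]\le CM^{-2}+o(1).
\]
Letting $M\to\infty$, we conclude that $\phi_\infty^2$ has mean at least one. Hence $\phi_\infty=1$.

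\begin{proof}[Proof of Prop.~\ref{prop:flat}]
We have shown that $\phi\to1$ and $(\fb/b-1)_+\to0$ in probability. By \eqref{eq:bounded}, this implies
\[
\E_\bP\,\one_{\cA_0}\Big[(\phi^{-1}-1)_+^{24}+\big((\fb/b)^{1/2}-1\big)_+^{7/2}\Big]=o(1).
\]
By Markov's inequality, there is a set $\cA\subset\cA_0$ of probability $1-o(1)$ on which the average over $x$ of the bracket is $o(1)$. The first bound in \eqref{eq:flat} holds on $\cA_0$, because $G\ge\tG$. The second one follows from Lemma \ref{lm:poincare}, with $c_{xy}=\phi(x)\phi(y)$ and $w_x=\fb/b(x,x)$. Since the family $G$ was arbitrary, the errors are uniform. For $G=1$, \eqref{eq:mecke} and Lemma \ref{lm:energy} give $\av_x\E\,\phi(x)^2=1+o(1)$. So in this case $\phi$ converges to one also in $L^2$.
\end{proof}

\section{Energy of the trial state}\label{sec:trial}

In this section we prove Prop.~\ref{prop:trial}. Brackets denote expectations in $\psi$. We have $\varphi^2\le C/V$ and $|\nabla\varphi|^2\le C\lambda_L/V$. From \eqref{eq:E} and the last statement of Prop.~\ref{prop:flat}, we obtain $\cE(\hat n)=(1+o(1))\rho\lambda_L$.

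To bound the variance, we adapt the sum rule argument of \cite{W,St}. Fix $\eps>0$. By the variational principle for the scattering length, there are $R$ and an even function $j:\bZ^3\to[0,1]$, equal to one outside $Q_R(0)$, such that
\[
e_j=2\sum|\nabla j|^2+Uj(0)^2\le8\pi\fa+\eps .
\]
We define the multiplication operator $J_x$ as follows. It equals $1$ if $Q_R(x)$ is empty, $j(x-y)$ if this cube contains a single particle at $y$, and $0$ otherwise. Let
\[
A_x^*=a_x^*J_x,\qquad A^*=\sum_x\varphi(x)A_x^*,\qquad\cO=[A,[H,A^*]].
\]
By Lemma \ref{lm:density} i), $J_x=1$ with probability $1-O(\rho)$. Hence
\[
\langle[\hat n,A^*]\rangle=\sqrt\rho\sum_x\varphi(x)^2\,\E\,\phi(x)J_x=(1+o(1))\sqrt\rho .
\]
The left side equals $\langle\hat n\psi,(A^*-A)\psi\rangle$. The vector $(A^*-A)\psi$ is orthogonal to $\psi$. Its excitation energy is at most $2\langle\cO\rangle$, because $\langle\cO\rangle$ is the sum of the excitation energies of $A^*\psi$ and $A\psi$. Therefore
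\begin{equation}\label{eq:sumrule}
(1-o(1))\rho\le\frac{2\langle\cO\rangle}{\gamma_L}\Var\hat n .
\end{equation}

The commutator $[A_x,[H,A_y^*]]$ vanishes unless $y$ lies within a fixed distance of $x$. It acts on a fixed cube around $x$. It is bounded by $C(1+N_x)^2$, where $N_x$ counts the particles in that cube. By Lemma \ref{lm:density} i), we may replace $\varphi(y)$ with $\varphi(x)$ and omit the points near the boundary. This gives
\[
\langle\cO\rangle=\sum_x\varphi(x)^2\langle\cO_x\rangle+o_L(1),\qquad\cO_x=\sum_y[A_x,[H,A_y^*]].
\]
Away from the boundary, $\cO_x$ commutes with $N_x$. The term $-\mu N$ contributes $-\mu\sum_y[A_x,A_y^*]$, whose expectation is $-\mu+O(\rho^2)$. The remaining part of $\cO_x$ vanishes for $N_x=0$. We write it as $\sum_{y,z}\mathsf o(y,z)a_y^*a_z$ plus an operator bounded by $CN_x(N_x-1)$.

The sum of the coefficients $\mathsf o(y,z)$ can be computed on a large torus, with $\mu=0$ and $\varphi=1$. There the constant one-particle function $\Omega_1$ is annihilated by $H$ and by $HA$, and $A^*\Omega_1$ is the two-particle function $\sqrt2\,j(x-y)$. Hence $\sum_{y,z}\mathsf o(y,z)=2e_j$.

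In the following bounds we average over $x$. By Prop.~\ref{prop:flat}, $\langle a_y^*a_z\rangle=\rho\,\E\,\phi(y)\phi(z)=(1+o(1))\rho$. Moreover $\langle N_x(N_x-1)\rangle=o(1)\rho$. Indeed, $\langle n_y(n_y-1)\rangle\le C\rho^2$ by Lemma \ref{lm:energy}. For $y\ne z$, the probability that $n_y=n_z=1$ is at most $\rho\,\E[\phi(y)^2\one(n_z\ge1)]=o(1)\rho$. We conclude that
\[
\langle\cO\rangle\le2e_j\rho-\mu+o(1)\rho\le(8\pi\fa+2\eps+o(1))\rho .
\]
Since $\eps$ is arbitrary, \eqref{eq:sumrule} gives $\Var\hat n\ge(1-o(1))\gamma_L/(16\pi\fa)$. This completes the proof of Prop.~\ref{prop:trial}.

\appendix
\section{Two standard estimates}\label{app}

We use the main theorem of \cite{MNW}. Let $e_U(\varrho)$ be the ground state energy per unit volume of the Bose-Hubbard gas on $\bZ^3$, at density $\varrho$, in the thermodynamic limit with periodic boundary conditions. This function is convex, and $e_U(\varrho)=4\pi\fa\varrho^2(1+O(\varrho^{1/6}))$ for every $U>0$.

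\begin{lemma}\label{lm:energy}
If $\|G\|=1$ and $\cE(G)\le1$, then
\[
\E\,G^2N=(1+o(1))\rho V,\qquad\av_x\E\,G^2n_x(n_x-1)\le(\fb^2+o(1))\rho^2 .
\]
\end{lemma}
\begin{proof}
Let $E(U',\mu')$ be the ground state energy of \eqref{eq:H} with other parameters and the same boundary values. A change of boundary conditions, or the removal of a layer of sites, affects only terms that are bounded by $\eps\sum_xn_x(n_x-1)+C_\eps L^2$, apart from the positive interaction in that layer. For fixed $U'$ and $\mu'/\rho$, we can therefore compare with periodic boxes at couplings $U'\pm2\eps$. We obtain
\[
E(U',\mu')/V=\min_\varrho\big(e_{U'}(\varrho)-\mu'\varrho\big)+o(1)\rho^2=-(1+o(1))\frac{\mu'^2}{16\pi\fa(U')} .
\]
By the variational principle,
\[
E(U,\mu)+1\ge E(U',\mu')+\frac{U-U'}2\sum_x\E\,G^2n_x(n_x-1)-(\mu-\mu')\E\,G^2N .
\]
We choose $(U',\mu')=(U,(1\pm\delta)\mu)$ and $(U',\mu')=(U-\delta,\mu)$, and let $\delta\to0$ at the end. Since the derivative of $8\pi\fa$ with respect to $U$ is $\fb^2$, the lemma follows.
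\end{proof}

In the last lemma, $\|\xi\|_q=(V^{-1}\sum|\xi|^q)^{1/q}$, for functions on sites or on edges.

\begin{lemma}\label{lm:poincare}
Let $c_{xy},w_x>0$, and set $\sigma=(c^{-1/2}-1)_+$ and $\theta=(w^{1/2}-1)_+$. Assume that $\|\sigma\|_{24}+\|\theta\|_{7/2}\le\eps\le1$. Then, for all $f$ vanishing outside $\Lambda$,
\[
\lambda_L\sum_xw_xf(x)^2\le(1+C\eps)\sum_{\{x,y\}}c_{xy}(f(x)-f(y))^2 .
\]
\end{lemma}
\begin{proof}
We have $f=T\nabla f$, where $T=(-\Delta)^{-1}\nabla^T$ has norm $\lambda_L^{-1/2}$ from $L^2$ to $L^2$. The Dirichlet eigenfunctions, labelled by $k\in\{1,\dots,L\}^3$, and their normalized gradients are uniformly bounded orthonormal systems. The eigenvalues are at least $c|k|^2/L^2$. By the Hausdorff-Young and H\"older inequalities, $T$ has norm at most $CL$ from $L^t$ to $L^q$ whenever $t\le2\le q$ and $1/t-1/q<1/3$.

Let $u=c^{1/2}\nabla f$, so that $\nabla f=\min(c^{-1/2},1)u+\sigma u$. We take $1/t=1/2+1/24$ and $1/q=1/2-2/7$, which is allowed because $1/24+2/7<1/3$. Then $\|f\|_2\le(\lambda_L^{-1/2}+C\eps L)\|u\|_2$ and $\|f\|_q\le CL\|u\|_2$. The lemma follows from $\|w^{1/2}f\|_2\le\|f\|_2+\|\theta\|_{7/2}\|f\|_q$.
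\end{proof}

\end{document}
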